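\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ThmABC}{Theorem}
\renewcommand{\theThmABC}{\Alph{ThmABC}}
\newtheorem{CorABC}[ThmABC]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\FS}{\mathfrak{S}}
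\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Pri}{\boldsymbol{\Delta}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Disp}{Disp}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title{The $p$-adic cohomology of the stack of Barsotti--Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
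We compute the Hodge and crystalline cohomology of the moduli stack of $p$-divisible groups, and of its analogue for a reductive group $G$ with a minuscule cocharacter. The answer is the cohomology of $G(\ZZ_p)$ tensored with the cohomology of a flag variety. This holds rationally for every $p$, and integrally when $p-1$ exceeds the dimension of the flag variety.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

A characteristic class of $p$-divisible groups is a cohomology class on their moduli stack. This stack is the limit of a tower of smooth algebraic stacks, one for each truncation level \cite{Ill85}, so it has Hodge and crystalline cohomology. Following a proposal of Drinfeld, Gardner and Madapusi \cite{GM} have attached a similar tower $\BT_n^{G,\mu}$ of smooth $p$-adic formal stacks to a reductive group scheme $G$ over $\ZZ_p$ and a minuscule cocharacter $\mu$. Groups of height $h$ and dimension $r$ correspond to $G=\GL_h$ and $\mu=(1^r,0^{h-r})$.

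Away from $p$ the characteristic classes are well understood. Brokemper \cite{Bro} determined the Chow ring of the stack of truncated Barsotti--Tate groups in characteristic $p$ up to $p$-torsion. Rationally it is the Chow ring of a Grassmannian, and the same holds for the stack of $G$-zips with a flag variety in place of the Grassmannian \cite{WZ}. These methods do not apply to $p$-adic cohomology theories, which see the unipotent and infinitesimal automorphisms. We know of no computation of the Hodge or crystalline cohomology of the tower for a non-central $\mu$, nor of a finiteness theorem for it. This is the problem treated here.

Let $k=\bar\FF_p$, $W=W(k)$ with Frobenius $\sigma$, and $K=W[1/p]$. Let $\cX_n$ be the base change of $\BT_n^{G,\mu}$ to $W$, and $\cX=\lim_n\cX_n$. We set
\[
H^q(\cX/p^m,\Omega^i)=\colim_nH^q(\cX_n\otimes W/p^m,\Omega^i),
\]
and define $H^s_{\cris}(\cX/p^m)$ in the same way from the crystalline cohomology of the special fibers over $W/p^m$. The derived limit over $m$ gives $H^q(\cX,\Omega^i)$ and $H^s_{\cris}(\cX)$; see \S\ref{Se:theories}.

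Let $\Pi=G(\ZZ_p)$. Let $\Fl$ be the flag variety of type $\mu$ and $d=\dim\Fl$; thus $d=r(h-r)$ for $p$-divisible groups. We write $H^{2i}(\Fl)$ for its Chow group in codimension $i$, a finite free $\ZZ$-module. Using continuous group cohomology, put
\[
V^s_i(\Lambda)=H^{s-2i}(\Pi,\Lambda)\otimes_{\ZZ}H^{2i}(\Fl),
\qquad\Lambda\in\{\ZZ/p^m,\ZZ_p,\QQ_p\}.
\]

\begin{ThmABC}
\label{Th:A}
For every prime $p$ and every pair $(G,\mu)$ there are isomorphisms
\[
H^{s-i}(\cX,\Omega^i)[1/p]\cong V^s_i(\QQ_p)\otimes K,\qquad
H^s_{\cris}(\cX)[1/p]\cong\bigoplus_iV^s_i(\QQ_p)\otimes K,
\]
compatible with products. Frobenius acts on the $i$th summand by $p^i\otimes\sigma$. The torsion of each group $H^q(\cX,\Omega^i)$ and $H^s_{\cris}(\cX)$ has finite exponent.
\end{ThmABC}

By Lazard \cite{Laz}, $H^*(\Pi,\QQ_p)$ is the cohomology of the Lie algebra of $G$, an exterior algebra. For $\GL_h$ its generators have degrees $1,3,\ldots,2h-1$. So $p$-divisible groups of height $h$ have $h$ independent characteristic classes of odd degree and slope zero.

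\subsection{Integral coefficients}

\begin{ThmABC}
\label{Th:B}
Let $s\ge0$, and assume one of the following.
\begin{enumerate}
\item[(a)] $d<p-1$.
\item[(b)] $G=\GL_h$ or $G=\GSp_{2g}$, and $s<p-2$.
\end{enumerate}
Then for all $m\ge1$ there are isomorphisms
\[
H^{s-i}(\cX/p^m,\Omega^i)\cong V^s_i(\ZZ/p^m)\otimes W,\qquad
H^s_{\cris}(\cX/p^m)\cong\bigoplus_iV^s_i(\ZZ/p^m)\otimes W,
\]
with Frobenius as in Theorem \ref{Th:A}, and likewise for $\cX$ with $\ZZ_p$ in place of $\ZZ/p^m$. In case {\rm(a)} the isomorphisms for Hodge cohomology are compatible with products.
\end{ThmABC}

For example, $H^*(\cX,\cO)\cong H^*(\Pi,\ZZ_p)\otimes W$ if $d<p-1$. Counting lengths shows that in this case the Hodge--de Rham spectral sequence degenerates modulo each $p^m$. The prismatic cohomology is given in Proposition \ref{Pr:prismatic}.

Some restriction on $p$ is needed: the formula already fails for $p=2$ and $d=1$ (Example \ref{Ex:small}). We do not determine the integral cohomology outside the range of Theorem \ref{Th:B}, nor the cohomology at a fixed level $n$.

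\subsection{Chern classes and displays}

For $p$-divisible groups the factor $H^*(\Fl)$ has the expected origin.

\begin{CorABC}
\label{Co:C}
Let $X$ be the universal $p$-divisible group of height $h$ and dimension $r$, where $0<r<h$ and $p>r(h-r)+1$. The Hodge cohomology ring of $\cX$ is free of rank $\binom hr$ over $H^*(\GL_h(\ZZ_p),\ZZ_p)\otimes W$, and as an algebra over this ring it is generated by the Chern classes of $\omega_X$ and $\omega_{X^\vee}$. The same holds for $\cX/p^m$ with $\ZZ/p^m$ in place of $\ZZ_p$.
\end{CorABC}

The other factor is topological. Let $\Disp_n^{G,\mu}$ be the stack over $k$ of $n$-truncated $(G,\mu)$-displays, and define the \'etale cohomology of the tower $\Disp^{G,\mu}$ by the same limit process.

\begin{CorABC}
\label{Co:D}
We have $H^s_{\et}(\Disp^{G,\mu},\ZZ_p)[1/p]\cong H^s(\Pi,\QQ_p)$. Under the hypotheses of Theorem \ref{Th:B} we have $H^s_{\et}(\Disp^{G,\mu},\ZZ/p^m)\cong H^s(\Pi,\ZZ/p^m)$.
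\end{CorABC}

\subsection{Related work}

The closest earlier result is due to Barthel, Schlank, Stapleton, and Weinstein \cite{BSSW}. They compute the rational cohomology of the structure sheaf on the formal neighborhood of the closed point of $\cX$ for $r=1$, that is, on Lubin--Tate space modulo the Morava stabilizer group. They compare it with pro-\'etale cohomology of the generic fiber, which they evaluate in a second presentation. Our proof of Theorem \ref{Th:A} follows this strategy for the whole stack and all $(G,\mu)$. It does not recover their local statement.

The second presentation used here rests on the classification of $p$-divisible groups over $\cO_C$ by Scholze and Weinstein \cite{SW13,SW20}. For $\GL_h$ it is worked out by Gerth \cite{Ger}; see also \cite[\S11]{Zha}. Hodge cohomology of classifying stacks was studied by Totaro \cite{Tot}. Kubrak and Prikhodko \cite{KP} developed integral $p$-adic Hodge theory for smooth stacks with finitely generated Hodge cohomology. In our case such finiteness has to be proved.

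\subsection{On the proofs}

Each $\cX_n$ has dimension zero. However, the truncation maps kill infinitesimal automorphisms modulo $p$, so $\cX$ has a cotangent bundle of rank $d$. It follows that the Frobenius on the prismatic cohomology $D$ of $\cX$ has height at most $d$. We use this twice.

First, $D$ differs from its perfection only by bounded torsion. The perfection is almost the cohomology of the generic fiber, which is $[\Fl/\Pi]$ if higher rank points are handled suitably. This gives Theorem \ref{Th:A}, and it shows that over $W[[u]]$ the cohomology of $D/p^m$ is finitely generated up to bounded $u$-torsion.

Second, Frobenius multiplies the exponent of this torsion by $p$, while the height bound lets it grow by at most $d$. For $d<p-1$ the torsion must vanish. For smooth proper schemes such vanishing is due to Min \cite{Min} and Li and Liu \cite{LL}, and we use the annihilator argument of the latter. The cohomology of $D/p^m$ is then the unique lattice of small height in a known \'etale $\varphi$-module, and the Nygaard filtration extracts the Hodge cohomology.

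\subsection{Outline}

After two algebraic lemmas in \S\ref{Se:modules}, we set up the cohomology of $\cX$ in \S\ref{Se:stack} and prove the height bound in \S\ref{Se:prismatic}. The generic fiber is described in \S\ref{Se:generic} and compared with prismatic cohomology in \S\ref{Se:comparison}. Theorems \ref{Th:A} and \ref{Th:B} are proved in \S\ref{Se:proof-A} and \S\ref{Se:proof-B}, and the corollaries in \S\ref{Se:complements}.

\subsection{Notation}

Let $C$ be the completed algebraic closure of $K$, with Galois group $\Gal_K$. Let $\Ainf=W(\cO_C^\flat)$, $\epsilon=(1,\zeta_p,\ldots)$, and
\[
\nu=[\epsilon^{1/p}]-1,\qquad\xi=\varphi(\nu)/\nu .
\]
Then $\Ainf/\xi=\cO_C$, and $\nu$ maps to $\zeta_p-1$. Let $\FS=W[[u]]$ with $\varphi(u)=u^p$ and $E=u-p$. The choice of $p^\flat\in\cO_C^\flat$ gives a flat map of prisms $(\FS,(E))\to(\Ainf,(\xi))$, $u\mapsto[p^\flat]$. Quotients, tensor products, and completions of complexes are derived.

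\section{Complete modules}
\label{Se:modules}

\subsection{Nearly finite modules}

Let $A$ be a noetherian ring and $\varpi\in A$. We call an $A$-module $M$ \emph{nearly finite} if $\varpi^aM$ is finitely generated for some $a$. These modules form a Serre subcategory. The $\varpi$-power torsion of such a module has finite exponent, and the quotient by it is finitely generated.

If $A'$ is a flat and $\varpi$-complete $A$-algebra and $N$ is a complex with nearly finite cohomology, then
\begin{equation}
\label{Eq:no-completion}
H^s(N\hot_AA')=H^s(N)\otimes_AA'.
\end{equation}
Indeed, the right side is an extension of a finitely presented $A'$-module by a module killed by a power of $\varpi$. So $N\otimes_AA'$ is already complete.

\begin{Lemma}
\label{Le:descent-finite}
Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$, and let $O\subseteq O'$ be an extension of complete valuation rings of rank one. Let $N$ be a $\varpi$-complete complex of $O$-modules. If $H^s(N\hot_OO')[1/\varpi]$ has finite dimension over $O'[1/\varpi]$, then $H^s(N)$ is nearly finite.
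\end{Lemma}

\begin{proof}
The $O$-module $O'$ is the filtered union of its saturated finite free submodules $L$. Each $L$ is a direct summand because $O'/L$ is flat and $L$ is complete. Hence $H^s(N)\otimes_OO'\to H^s(N\hot_OO')$ is injective, and $H^s(N)[1/\varpi]$ has finite dimension. Choose a finitely generated submodule of $H^s(N)$ with torsion quotient. The quotient is derived complete, and a derived complete torsion module is killed by a power of $\varpi$ by \cite{Bha}.
\end{proof}

\subsection{Isogenies}
\label{Se:isogenies}

A map of bounded below complexes of $\Ainf$-modules will be called a \emph{$\nu$-isogeny} if each cohomology module of its cone is killed by a power of $\nu$. Compositions of $\nu$-isogenies are $\nu$-isogenies.

On every bounded truncation of such a cone, a power of $\nu$ is zero in the derived category. Hence $\nu$-isogenies are preserved by $\Ainf$-linear exact functors of finite cohomological amplitude. Examples are reduction modulo $p^m$ or $\xi$, the $(p,\xi)$-completion, and the completed base change along $\varphi:\Ainf\to A_{\cris}$. For the last one, note that $\varphi$ makes $A_{\cris}/p$ a free module over $\Ainf/(p,\xi)$.

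Let $\Fm\subset\cO_C^\flat$ be the maximal ideal. A map of bounded below $(p,\xi)$-complete complexes is an \emph{almost isomorphism} if the cohomology of its cone modulo $(p,\xi)$ is killed by $\Fm$.

\begin{Lemma}
\label{Le:almost}
An almost isomorphism is a $\nu$-isogeny.
\end{Lemma}

\begin{proof}
Let $Q$ be the cone and $L=Q/(p,\xi)$. Since $\Fm$ is flat and $\Fm^2=\Fm$, we have $\Fm\otimes_{\cO_C^\flat}L=0$, so $L\cong L\otimes_{\cO_C^\flat}k$. By derived Nakayama, $Q\cong Q\hot_{\Ainf}W$. But $\nu$ maps to zero in $W$.
\end{proof}

\section{The stack and its differentials}
\label{Se:stack}

\subsection{Recollection}

For a $p$-complete $W$-algebra $S$ let $\cX(S)=\lim_{n,m}\cX_n(S/p^m)$. We will use only the following properties of the tower.

\begin{Thm}[Gardner--Madapusi]
\label{Th:GM}
\leavevmode
\begin{enumerate}
\item
The $p$-adic formal algebraic stack $\cX_n$ is quasicompact and smooth over $W$ with affine diagonal, and $\cX_{n+1}\to\cX_n$ is smooth and surjective.
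\item
For a $k$-algebra $R$, the tangent complex of $\cX_n$ at an $R$-point is a projective module of rank $d$ over $R\otimes^L_{\ZZ}\ZZ/p^n$, compatibly with change of $n$.
\item
For a $p$-torsion free perfectoid $\cO_C$-algebra $S$, the groupoid $\cX(S)$ is naturally equivalent to that of $G$-torsors $\cP$ over $A=W(S^\flat)$ with an isomorphism $\Phi:\varphi^*\cP[1/\xi]\cong\cP[1/\xi]$ which, \'etale locally on $S/p$, is given by an element of $G(A)\lambda(\xi)G(A)$.
\end{enumerate}
\end{Thm}

Here $\lambda$ is a fixed minuscule cocharacter.\footnote{It equals $\mu$ up to inversion and Galois conjugation, depending on conventions. These operations do not change the ring $H^*(\Fl)$. We normalize $\Fl$ by \eqref{Eq:shtukas} below.} Part (1) is \cite[Theorem D]{GM}. Part (2) is \cite[Theorem G]{GM} applied to trivial square zero extensions. For (3) see \cite[\S5.7 and Lemma 9.2.3]{GM}, and also \cite{Bar}. For $\GL_h$ the three statements go back to \cite[Th\'eor\`eme 4.4]{Ill85} and \cite[Theorem 17.5.2]{SW20}.

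\subsection{Cohomology theories}
\label{Se:theories}

Choose affine formal schemes $U_n$ with smooth surjections
\[
U_1\to\cX_1,\qquad U_{n+1}\to U_n\times_{\cX_n}\cX_{n+1}.
\]
The \v Cech nerve $U_n^\bullet=\Spf B_n^\bullet$ of $U_n\to\cX_n$ consists of smooth affine formal schemes. Let $B^\bullet$ be the $p$-completion of $\colim_nB_n^\bullet$. Then $\Spf B^\bullet$ is the \v Cech nerve of $\Spf B^0\to\cX$.

Let $A$ be a ring and $J$ an ideal with at most two generators. By a cohomology theory we mean a functor $F$ from $p$-completely smooth $W$-algebras to $J$-complete objects of the $\infty$-category $\cD^{\ge0}(A)$ which satisfies \'etale descent, and hence smooth descent. Then $F(\cX_n)=\Tot F(B_n^\bullet)$ does not depend on the atlas. We define
\[
F(\cX)=(\colim_nF(\cX_n))^\wedge_J .
\]
The theories $B\mapsto\Omega^i_{B/W}$ and $B\mapsto\Omega^\bullet_{B/W}=R\Gamma_{\cris}(B_k/W)$ give $R\Gamma(\cX,\Omega^i)$ and $R\Gamma_{\cris}(\cX)$. Their reductions modulo $p^m$ compute the groups of the introduction.

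Filtered colimits commute with totalizations of uniformly bounded below complexes. So $F(\cX)=\Tot F(B^\bullet)$, where $F(B^a)$ is the completion of $\colim_nF(B_n^a)$. For the same reason, $F(\cX)$ commutes with completed base changes of finite amplitude. Completion lowers degrees by at most two, so
\begin{equation}
\label{Eq:connectivity}
F(B)\in\cD^{>j}\text{ for all }B\quad\Longrightarrow\quad F(\cX)\in\cD^{>j-2}.
\end{equation}

\subsection{The cotangent bundle}

Let $L_n$ be the cotangent complex of $\cX_{n,k}$. The map $k\otimes^L\ZZ/p^{n+1}\to k\otimes^L\ZZ/p^n$ is bijective on $\pi_0$ and zero on $\pi_1$. By Theorem \ref{Th:GM}(2), the sheaves $\cH^0(L_n)$ and $\cH^1(L_n)$ are therefore vector bundles of rank $d$, and the truncation map induces an isomorphism on $\cH^0$ and zero on $\cH^1$. We write $\Omega_0=\cH^0(L_n)$ for every $n$. For $p$-divisible groups, $\Omega_0=\omega_X\otimes\omega_{X^\vee}$.

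\begin{Lemma}
\label{Le:vanishing}
We have $R\Gamma(\cX,\Omega^j)/p\cong\colim_nR\Gamma(\cX_{n,k},\bigwedge^j\Omega_0)$. In particular $R\Gamma(\cX,\Omega^j)=0$ for $j>d$.
\end{Lemma}

\begin{proof}
We work modulo $p$. On $U_n^a$ there is an exact sequence
\begin{equation}
\label{Eq:four-term}
0\to\Omega_0\to\Omega^1_{U_n^a}\to\Omega^1_{U_n^a/\cX_n}\to\cH^1(L_n)\to0.
\end{equation}
In the colimit over $n$ the last term vanishes, and we get a short exact sequence of flat cosimplicial modules. Hence $\colim_n\Omega^j_{U_n^\bullet}$ has a finite filtration with quotients
\[
\textstyle\colim_n\bigl(\bigwedge^{j-b}\Omega_0\otimes\Omega^b_{U_n^\bullet/\cX_n}\bigr),\qquad 0\le b\le j.
\]
The term $b=0$ gives the asserted complex. Let $b>0$. The direct image of $\Omega^b_{U_n^\bullet/\cX_n}$ on $\cX_n$ is acyclic, since over a smooth affine $T\to\cX_n$ it computes $\Omega^b_{T/T}=0$ by smooth descent. It stays acyclic after tensoring with a vector bundle. So the terms with $b>0$ do not contribute. The last assertion follows by $p$-completeness.
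\end{proof}

\section{Prismatic cohomology}
\label{Se:prismatic}

\subsection{Recollection}

Let $(A,I)$ be one of the prisms $(\FS,(E))$ and $(\Ainf,(\xi))$, let $x$ be the given generator of $I$, and let $\bar A=A/I$. For a $p$-completely smooth $W$-algebra $B$, let $\Pri(B)$ be the prismatic cohomology of $B_{\bar A}=B\hot_W\bar A$ relative to $A$, and let $\bar\Pri=\Pri/x$. We need the following results of \cite[Theorems 1.8, 1.16, 15.3]{BS}; see also \cite[\S5]{BL}.

The formation of $\Pri$ commutes with base change of prisms. There are $\varphi$-equivariant isomorphisms
\begin{equation}
\label{Eq:crystalline}
\Pri\otimes_{\FS,\varphi}\FS/u\cong R\Gamma_{\cris},\qquad
\Pri\hot_{\Ainf,\varphi}A_{\cris}\cong R\Gamma_{\cris}\hot_WA_{\cris}
\end{equation}
for $A=\FS$ and $A=\Ainf$, respectively. The filtration $\Fil_j=\tau^{\le j}\bar\Pri$ has graded pieces
\[
\gr_j\cong\Omega^j\hot_W(I/I^2)^{\otimes-j}[-j],
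\]
compatibly with products.

The Nygaard filtration gives cohomology theories $\cN^j$ for $j\ge0$ with $\cN^0=\varphi^*\Pri$. They come with transition maps $t:\cN^{j+1}\to\cN^j$, multiplication maps $\iota:\cN^j\to\cN^{j+1}$, and divided Frobenius maps $\psi_j:\cN^j\to\Pri$. Here $\psi_0$ is the linearized Frobenius, $t\iota=x$, and $\psi_{j+1}\iota=\psi_j$. There is a map of exact triangles
\begin{equation}
\label{Eq:Nygaard}
\begin{array}{ccccc}
\cN^{j+1}&\xrightarrow{\;t\;}&\cN^j&\longrightarrow&\Fil_j\\[2pt]
\big\downarrow{\scriptstyle\psi_{j+1}}&&\big\downarrow{\scriptstyle\psi_j}&&\big\downarrow\\[2pt]
\Pri&\xrightarrow{\;x\;}&\Pri&\longrightarrow&\bar\Pri
\end{array}
\end{equation}
and $\psi_j(B)$ is an isomorphism when $j$ is at least the relative dimension of $B$.

\subsection{The height of Frobenius}

\begin{Prop}
\label{Pr:height}
For $j\ge d$ the maps $\Fil_j(\cX)\to\bar\Pri(\cX)$ and $\psi_j:\cN^j(\cX)\to\Pri(\cX)$ are isomorphisms. For all $j$ and $m$, their cones modulo $p^m$ lie in $\cD^{>j}$.
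\end{Prop}

\begin{proof}
Let $P_j=\tau^{>j}\bar\Pri$ and let $Q_j$ be the cone of $\psi_j$. By \eqref{Eq:Nygaard} we have exact triangles
\[
\gr_{j+1}\to P_j\to P_{j+1},\qquad Q_{j+1}\to Q_j\to P_j .
\]
Descending induction gives $Q_j(B)\in\cD^{>j}$ for each $B$. By Lemma \ref{Le:vanishing}, $P_j(\cX)$ is independent of $j\ge d$, so it vanishes by \eqref{Eq:connectivity}. Then $Q_j(\cX)$ is independent of $j\ge d$ and vanishes for the same reason.

It follows that for any $j$, both $P_j(\cX)$ and $Q_j(\cX)$ are finite successive extensions of the complexes $\gr_i(\cX)$ with $j<i\le d$. Finally $\gr_i(\cX)/p^m\in\cD^{\ge i}$.
\end{proof}

\begin{Cor}
\label{Co:V}
Let $M=H^s(\Pri(\cX))$ and $e=d$, or let $M=H^s(\Pri(\cX)/p^m)$ and $e=\min(s,d)$. There is a linear map $v:M\to\varphi^*M$ whose compositions with $\psi_0:\varphi^*M\to M$ in both orders are $x^e$.
\end{Cor}

\begin{proof}
The map $\psi_e$ is bijective in degree $s$. Take $v=t^e\psi_e^{-1}$. Then $\psi_0v=x^e$ by \eqref{Eq:Nygaard}, and $v\psi_0=t^e\iota^e=x^e$.
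\end{proof}

\subsection{Splitting}

The following is the antisymmetrization argument of \cite{DI}.

\begin{Lemma}
\label{Le:splitting}
There is a map $\gr_j(\cX)\to\Fil_j(\cX)$ whose composition with the projection to $\gr_j(\cX)$ is multiplication by $j!$.
\end{Lemma}

\begin{proof}
It suffices to construct such a map functorially in $B$. By \cite[Proposition 4.15]{BS} or \cite[Proposition 3.2.1]{ALB}, the projection $\Fil_1\to\gr_1$ is a shift and twist of the map of completed cotangent complexes $L_{B_{\bar A}/A}\to L_{B_{\bar A}/\bar A}$. Since $A$ is a $W$-algebra, the map $L_{B/W}\hot_BB_{\bar A}\to L_{B_{\bar A}/A}$ is a section. Now compose the antisymmetrization $\Omega^j\to(\Omega^1)^{\otimes j}$ with the $j$th tensor power of this section and with the product $\Fil_1^{\otimes j}\to\Fil_j$.
\end{proof}

\section{The generic fiber}
\label{Se:generic}

We work on the v-site of affinoid perfectoid spaces $\Spa(R,R^+)$ over $C$, with the conventions of \cite{Sch17}. All constructions are compatible with the action of $\Gal_K$.

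\subsection{The period map}

Define a prestack and a v-stack by
\[
\cX^\natural(R,R^+)=\cX(R^\circ),\qquad\cY=[\Fl_C/\underline\Pi].
\]
For a $p$-complete $\cO_C$-algebra $S$, let $S^\natural$ be the v-sheaf $(R,R^+)\mapsto\Hom_{\cO_C}(S,R^\circ)$. It is important to use $R^\circ$ here and not $R^+$.

A $G$-shtuka over $(R,R^+)$ with one leg in characteristic zero is equivalent to a pro-\'etale $\Pi$-torsor with an equivariant map to the $B_{\mathrm{dR}}^+$-Grassmannian \cite[Proposition 2.5.1]{PR}. A minuscule Schubert variety in this Grassmannian is a flag variety \cite[Proposition 19.4.2]{SW20}. Thus
\begin{equation}
\label{Eq:shtukas}
\cY(R,R^+)\cong\{\text{$G$-shtukas over $(R,R^+)$ with one leg of type $\lambda$}\}.
\end{equation}
A pair $(\cP,\Phi)$ over $W(R^{\circ\flat})$ as in Theorem \ref{Th:GM}(3) restricts to such a shtuka. This defines a map $\pi:\cX^\natural\to\cY$.

A \emph{product of points} is a pair $(R,R^+)$ with $R^+=\prod_{i\in\Sigma}C_i^+$ and $R=R^+[1/p]$, where the $\Spa(C_i,C_i^+)$ are geometric points over $C$. Then $R^\circ=\prod_i\cO_{C_i}$. The space $\Spa(R,R^+)$ is strictly totally disconnected, and its set of components is the Stone--\v Cech compactification $\beta\Sigma$. Any affinoid perfectoid space is v-covered by the product of points obtained by choosing a geometric point above each of its points; see \cite[\S1]{Gle}.

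\begin{Prop}
\label{Pr:period}
The map $\pi$ is an equivalence on every product of points.
\end{Prop}

\begin{proof}
First consider a single point $(C',C'^+)$. Neither side depends on $C'^+$. Let $A'=W(\cO_{C'}^\flat)$. By Fargues' theorem \cite[Theorem 14.1.1]{SW20}, restriction is a tensor equivalence from finite free Breuil--Kisin--Fargues modules over $A'$ to shtukas with one leg. By the Tannakian formalism, $\pi$ is fully faithful.

Let a $G$-shtuka of type $\lambda$ be given. Every $G$-bundle on the Fargues--Fontaine curve comes from a $G$-isocrystal \cite{Far}, so the shtuka extends, together with its Frobenius, to the whole analytic locus of $\Spa A'$. The extension is algebraic over the punctured spectrum of $A'$ by \cite[Theorem 14.2.1]{SW20}, and a $G$-torsor there is trivial by \cite{Ans}. Hence the shtuka comes from an element $\Phi\in G(A'[1/\xi])$.

The image of $\Phi$ in the $B_{\mathrm{dR}}^+$-Grassmannian lies in the Schubert variety of $\lambda$. As this is a flag variety, $G(\cO_{C'})$ acts transitively on its $C'$-points. So $\Phi=g\lambda(\xi)g'$ with $g\in G(A')$ and
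\[
g'\in G(A'[1/\xi])\cap G(B_{\mathrm{dR}}^+(C'))=G(A').
\]
This proves essential surjectivity.

Now let $(R,R^+)$ be a product of points and consider
\[
\cX(R^\circ)\xrightarrow{\;\pi\;}\cY(R,R^+)\xrightarrow{\;\rho\;}\prod_i\cY(C_i,C_i^+).
\]
The components of $\Spec R^\circ$ are spectra of ultraproducts of the $\cO_{C_i}$, which are strictly henselian. Hence \'etale covers of $\Spec R^\circ/p$ split, and $\cX(R^\circ)$ is the quotient groupoid of $G(A)\lambda(\xi)G(A)$ by $\varphi$-conjugation under $G(A)$, where $A=\prod_iW(\cO_{C_i}^\flat)$. This is the product of the groupoids $\cX(\cO_{C_i})$, so $\rho\pi$ is an equivalence.

All $\Pi$-torsors over $\Spa(R,R^+)$ are trivial, with automorphism group $C(\beta\Sigma,\Pi)=\prod_i\Pi$ because $\Pi$ is compact. Moreover $\Fl(R)\to\prod_i\Fl(C_i)$ is injective. Hence $\rho$ is fully faithful, and $\pi$ is an equivalence.
\end{proof}

\begin{Cor}
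\label{Co:nerve}
Let $S^\bullet=B^\bullet\hot_W\cO_C$. Then $(S^0)^\natural\to\cY$ is surjective, with \v Cech nerve $(S^\bullet)^\natural$.
\end{Cor}

\begin{proof}
By Proposition \ref{Pr:period}, $\cY$ is the stackification of $\cX^\natural$. Stackification preserves fiber products, which identifies the nerve. A smooth surjection onto $\Spf\cO_{C_i}$ has a section, so every object of $\cX(\cO_{C_i})$ lifts successively to all $U_n$. Both $\cX^\natural$ and $(S^0)^\natural$ take a product of points to the product of the values, so the map is surjective on products of points.
\end{proof}

\subsection{\'Etale cohomology}

The Hochschild--Serre spectral sequence
\[
H^a(\Pi,H^b(\Fl_C,\ZZ/p^m))\Longrightarrow H^{a+b}(\cY,\ZZ/p^m)
\]
has finite terms by \cite{Laz}. So each $H^s(\cY,\ZZ_p)$ is finitely generated. We put $H^s(\cY,\QQ_p)=H^s(\cY,\ZZ_p)[1/p]$.

\begin{Lemma}
\label{Le:Leray-Hirsch}
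Let $\Lambda=\QQ_p$, or let $\Lambda=\ZZ/p^m$ and assume that $d<p-1$ or that $G$ is $\GL_h$ or $\GSp_{2g}$. There are $\Gal_K$-equivariant isomorphisms, compatible with change of $m$,
\[
H^s(\cY,\Lambda)\cong\bigoplus_iV_i^s(\Lambda)(-i).
\]
The filtration by the partial sums over $i\le j$ is multiplicative, with associated graded ring $H^*(\Pi,\Lambda)\otimes H^*(\Fl_C,\Lambda)$.
\end{Lemma}

\begin{proof}
We need $\Gal_K$-invariant classes in the groups $H^{2i}(\cY,\ZZ_p(i))$ which restrict to a basis of $H^*(\Fl_C,\Lambda)$. Given these, the Leray--Hirsch theorem for $\cY\to[\Spa C/\underline\Pi]$ yields the decomposition, and the filtration is that of the spectral sequence.

If $\Pi$ acts on $\Fl$ through an algebraic group $G'$ over $K$, the simplicial map $\Fl\times\underline\Pi^\bullet\to\Fl\times G'^\bullet$ lets us pull back classes from the algebraic stack $[\Fl/G']_C$. For $\GL_h$ and $\GSp_{2g}$ we take $G'=G$ and polynomials in the Chern classes of the tautological bundles.

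In general let $G'$ be the product of the simple factors of the adjoint group of $G_K$ on which $\mu$ is non-trivial. Let $w$ be the order of its Weyl group. Then $[\Fl/G']=BP'$ for a parabolic subgroup $P'$. After inverting $w$, the cohomology of $BP'_C$ embeds into that of the classifying stack of a split maximal torus, and it surjects onto the cohomology of $\Fl_C$ \cite{Bor,Dem}. This settles the case $\Lambda=\QQ_p$.

It remains to see that $p\nmid w$ when $d<p-1$. In a simple factor with Coxeter number $c$, the unipotent radical of $P'$ contains a root of each height $1,\ldots,c-1$. So $c\le d+1<p$. The order of the Weyl group is the product of the fundamental degrees, and these are at most $c$.
\end{proof}

\section{Comparison with the generic fiber}
\label{Se:comparison}

In this section $A=\Ainf$ and $D_A=\Pri(\cX)$. Let $\bA$ be the v-sheaf $(R,R^+)\mapsto W(R^{\circ\flat})$. We write $R\Gamma(-,\bA)$ for the $(p,\xi)$-completion of its cohomology. The sheaf $\bA/(p,\xi)$ is almost isomorphic to $\cO^+/p$.

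\begin{Prop}
\label{Pr:comparison}
There are $\nu$-isogenies of $E_\infty$-algebras over $A$, compatible with $\varphi$ and $\Gal_K$,
\[
D_A\longrightarrow R\Gamma(\cY,\bA)\longleftarrow R\Gamma(\cY,\ZZ_p)\otimes_{\ZZ_p}A .
\]
\end{Prop}

For a complete complex $N$ with a Frobenius $N\to\varphi_*N$, let $N_{\perf}$ be the completion of $\colim_a\varphi^a_*N$. The proposition will follow from three lemmas.

\begin{Lemma}
\label{Le:perfection}
The map $D_A\to(D_A)_{\perf}$ is a $\nu$-isogeny.
\end{Lemma}

\begin{proof}
By Corollary \ref{Co:V}, the kernel and cokernel of $\varphi_*^{a-1}H^s(D_A)\to\varphi_*^aH^s(D_A)$ are killed by $\varphi^{-a}(\xi)^d$. The product
\[
\varphi^{-1}(\xi)\cdots\varphi^{-a}(\xi)=\nu/\varphi^{-a}(\nu)
\]
divides $\nu$ for every $a$. So the map from $D_A$ to the uncompleted colimit is a $\nu$-isogeny, and completion preserves this property.
\end{proof}

For a $p$-complete $\cO_C$-algebra $S$ let $\Pri_S$ be its derived prismatic cohomology over $A$. We recall from \cite[Corollary 7.3 and \S8]{BS} that $S\mapsto(\Pri_S)_{\perf}$ satisfies descent for $p$-complete arc covers, and that every $S$ has an arc cover by a perfectoid ring. If $S$ is a quotient of a perfectoid ring, there is a universal perfectoid $S$-algebra $\tilde S$, and $(\Pri_S)_{\perf}=W(\tilde S^\flat)$. In particular, evaluation on the maps $S\to R^\circ$ defines a natural map
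\[
(\Pri_S)_{\perf}\to R\Gamma(S^\natural,\bA).
\]

\begin{Lemma}
\label{Le:arc}
This map is an almost isomorphism.
\end{Lemma}

\begin{proof}
Let $S$ be perfectoid. Then $S^\natural$ is the affinoid perfectoid space given by $S[1/p]$ and its smallest ring of integral elements containing $\cO_C$, and $S\to S[1/p]^\circ$ has almost zero kernel and cokernel. The assertion follows from the almost acyclicity of $\cO^+$ \cite[Proposition 8.8]{Sch17}. It then holds for quotients of perfectoid rings, since neither side changes when $S$ is replaced by $\tilde S$.

In general choose an arc cover $S\to S'$ with $S'$ perfectoid. The terms of its completed \v Cech nerve are quotients of perfectoid rings. So it suffices to show that $S'^\natural\to S^\natural$ is surjective. Let $S\to R^\circ$ be given. Above each point of $\Spa(R,R^+)$ choose a geometric point $(C_i,C_i^+)$ so large that $S\to\cO_{C_i}$ extends to $S'$. The given map lifts over the resulting product of points.
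\end{proof}

\begin{Lemma}
\label{Le:primitive}
The map $R\Gamma(\cY,\ZZ_p)\otimes A\to R\Gamma(\cY,\bA)$ is an almost isomorphism.
\end{Lemma}

\begin{proof}
The source is complete because each $H^s(\cY,\ZZ_p)$ is finitely generated. We must show that $R\Gamma(Z,\FF_p)\otimes\cO_C/p\to R\Gamma(Z,\cO^+/p)$ has almost zero cone for $Z=\cY$. For $Z=\Fl_C$ this is the primitive comparison theorem \cite[Theorem 5.1]{Sch13}. Passing to $Z=\Fl_C\times\underline\Pi^a$ tensors both sides with $C(\Pi^a,\FF_p)$, by continuity of \'etale cohomology \cite[Proposition 14.9]{Sch17}. Now totalize over $a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pr:comparison}]
Derived prismatic cohomology commutes with completed filtered colimits. By \S\ref{Se:theories} we get $D_A=\Tot\Pri_{S^\bullet}$ and $(D_A)_{\perf}=\Tot(\Pri_{S^\bullet})_{\perf}$. Lemma \ref{Le:arc} and Corollary \ref{Co:nerve} give an almost isomorphism $(D_A)_{\perf}\to R\Gamma(\cY,\bA)$. Now apply Lemmas \ref{Le:almost}, \ref{Le:perfection}, and \ref{Le:primitive}.
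\end{proof}

\section{Proof of Theorem \ref{Th:A}}
\label{Se:proof-A}

We keep $A=\Ainf$ and write $V_i^s=V_i^s(\QQ_p)$.

\subsection{Hodge cohomology}

The element $\nu$ is invertible in $C$. So Proposition \ref{Pr:comparison} modulo $\xi$ and Lemma \ref{Le:Leray-Hirsch} give $\Gal_K$-equivariant isomorphisms
\begin{equation}
\label{Eq:HT}
H^s(D_A/\xi)[1/p]\cong H^s(\cY,\QQ_p)\otimes C\cong\bigoplus_iV_i^s\otimes C(-i).
\end{equation}
By Proposition \ref{Pr:height} and Lemma \ref{Le:splitting}, the filtration $\Fil_j(\cX)$ of $D_A/\xi$ is finite and splits after inverting $p$. Hence each complex $(R\Gamma(\cX,\Omega^j)\hot_W\cO_C)[1/p]$ has finite-dimensional cohomology groups. Lemma \ref{Le:descent-finite} shows that the $W$-modules $H^q(\cX,\Omega^j)$ are nearly finite. By \eqref{Eq:no-completion}, the induced filtration of \eqref{Eq:HT} has graded pieces $H^{s-j}(\cX,\Omega^j)\otimes_WC(-j)$.

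By Tate \cite{Tat}, the space of $\Gal_K$-invariants of $C(i)$ is $K$ for $i=0$ and zero otherwise. So the $j$th step of this filtration is the sum of the terms with $i\le j$ in \eqref{Eq:HT}. Passing to graded pieces, twisting, and taking invariants, we obtain
\[
H^{s-j}(\cX,\Omega^j)[1/p]\cong V_j^s\otimes K.
\]
These isomorphisms come from an isomorphism of filtered rings, so they respect products.

\subsection{Crystalline cohomology}

The value on $\cX$ of the theory $\Omega^{\ge j}$ is independent of $j>d$, hence zero by \eqref{Eq:connectivity}. So the Hodge filtration of $R\Gamma_{\cris}(\cX)$ is finite, and $H^s_{\cris}(\cX)$ is nearly finite. This proves the statement on torsion.

Apply the completed base change along $\varphi:A\to A_{\cris}$ to Proposition \ref{Pr:comparison}, and then invert $\varphi(\nu)=[\epsilon]-1$. By \S\ref{Se:isogenies}, \eqref{Eq:crystalline}, and \eqref{Eq:no-completion} we get
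\[
H^s_{\cris}(\cX)\otimes_WB_{\cris}\cong H^s(\cY,\QQ_p)\otimes B_{\cris},
\]
compatibly with $\varphi$, $\Gal_K$, and products. The decomposition of Lemma \ref{Le:Leray-Hirsch} is the decomposition into eigenspaces for $\Gal_K$, so it is multiplicative. The invariants of $\QQ_p(-i)\otimes B_{\cris}$ form the isocrystal $(K,p^i\sigma)$. Taking invariants finishes the proof. \qed

\section{Proof of Theorem \ref{Th:B}}
\label{Se:proof-B}

\subsection{Modules of small height}

The next two lemmas are standard; compare \cite{LL}. Note that the first requires no finite generation.

\begin{Lemma}
\label{Le:torsion}
Let $e<p-1$, and let $T$ be an $\FS$-module killed by a power of $u$. If multiplication by $E^e$ on $\varphi^*T$ factors $\FS$-linearly through $T$, then $T=0$.
\end{Lemma}

\begin{proof}
Let $J$ be the annihilator of $T$. Since $\varphi:\FS\to\FS$ is finite free, the annihilator of $\varphi^*T$ is $\varphi(J)\FS$. Thus $E^eJ\subseteq\varphi(J)\FS$. The image of $J$ in $k[[u]]$ is $(u^a)$ for an integer $a\ge0$, and we get $a+e\ge pa$. So $a=0$ and $J=\FS$.
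\end{proof}

Let $\cM$ be an \'etale $\varphi$-module over $(\FS/p^m)[1/u]$. A \emph{lattice of height $\le e$} in $\cM$ is a finitely generated $\varphi$-stable $\FS$-submodule $M$ with $M[1/u]=\cM$ such that $E^e$ kills the cokernel of $\varphi^*M\to M$.

\begin{Lemma}
\label{Le:lattice}
If $e<p-1$, then $\cM$ has at most one lattice of height $\le e$.
\end{Lemma}

\begin{proof}
The sum of two such lattices is again one, so it suffices to consider two lattices $M\subseteq M'$. Let $v:\cM\to\varphi^*\cM$ be $E^e$ times the inverse of the linearized Frobenius. It sends $M$ into $\varphi^*M$ and $M'$ into $\varphi^*M'$. Hence Lemma \ref{Le:torsion} applies to $M'/M$.
\end{proof}

\subsection{Prismatic cohomology}

From now on $A=\FS$. Let $N=\infty$ in case (a) and $N=p-2$ in case (b), so that Theorem \ref{Th:B} concerns the degrees $s<N$. Fix $m$, and put
\[
D=\Pri(\cX),\qquad M^s=H^s(D/p^m),\qquad V_i^s=V_i^s(\ZZ/p^m).
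\]
Let $\FS\{-1\}$ be the second prismatic cohomology of $\PP^1$, and $\FS\{-i\}$ its $i$th tensor power. This module is free of rank one, and its linearized Frobenius has image $E^i\FS\{-i\}$. Its \'etale realization is $\ZZ_p(-i)$, and its crystalline realization is $(W,p^i\sigma)$.

\begin{Prop}
\label{Pr:prismatic}
For $s\le N$ there are $\varphi$-equivariant isomorphisms, compatible with change of $m$,
\[
M^s\cong\bigoplus_iM^s_i,\qquad M_i^s=V_i^s\otimes_{\ZZ_p}\FS\{-i\}.
\]
\end{Prop}

\begin{proof}
We have $D\hot_{\FS}\Ainf=D_{\Ainf}$, and $\nu$ is invertible in $C^\flat$. By Proposition \ref{Pr:comparison}, the $C^\flat$-vector spaces $H^s(D_{\Ainf}/p)[1/u]$ have finite dimension. Lemma \ref{Le:descent-finite} for $k[[u]]\subset\cO_C^\flat$ shows that $H^s(D/p)$ is nearly finite with respect to $u$, for all $s$. By induction on $m$ the same holds for all $M^s$. Now \eqref{Eq:no-completion} and Proposition \ref{Pr:comparison} give
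\begin{equation}
\label{Eq:etale-realization}
M^s\otimes_{\FS}W_m(C^\flat)\cong H^s(\cY,\ZZ/p^m)\otimes W_m(C^\flat).
\end{equation}
This is compatible with products, with $\varphi$, and with the Galois group of $K(p^{1/p^\infty})$.

Let $s\le N$, so that $e=\min(s,d)<p-1$. The maps $\psi_0$ and $v$ of Corollary \ref{Co:V} preserve the $u$-power torsion, which has finite exponent. By Lemma \ref{Le:torsion} it vanishes. Hence $M^s$ is finitely generated, and it is a lattice of height $\le e$ in the \'etale $\varphi$-module $M^s[1/u]$.

\'Etale $\varphi$-modules are equivalent to representations of the Galois group of $K(p^{1/p^\infty})$ by \cite{Fon}. So \eqref{Eq:etale-realization} and Lemma \ref{Le:Leray-Hirsch} identify $M^s[1/u]$ with $\bigoplus_iM^s_i[1/u]$. If $V_i^s\ne0$ then $i\le e$. Thus $\bigoplus_iM^s_i$ is a second lattice of height $\le e$, and Lemma \ref{Le:lattice} applies.
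\end{proof}

In particular $u$ and $E$ are injective on $M^s$ for $s\le N$. For $s<N$, \eqref{Eq:crystalline} therefore gives $H^s_{\cris}(\cX/p^m)\cong\sigma^*(M^s/uM^s)$. This is the crystalline part of Theorem \ref{Th:B}.

\subsection{Hodge cohomology}

For a cohomology theory $F$ we abbreviate $H^s(F(\cX)/p^m)$ by $h^s(F)$. By Lemma \ref{Le:splitting}, the filtration splits on $\Fil_{p-1}(\cX)$. By Proposition \ref{Pr:height}, $h^s(\Fil_j)=h^s(\bar\Pri)$ for $j\ge p-1$ and $s\le N$. Hence
\begin{equation}
\label{Eq:injective}
h^s(\Fil_j)\to h^s(\bar\Pri)\quad\text{is injective for all $j$ and all $s\le N$.}
\end{equation}
For $s<N$ we have $h^s(\bar\Pri)=M^s/EM^s$.

\begin{Lemma}
\label{Le:conjugate}
For $s<N$, the image of $h^s(\Fil_j)$ in $M^s/EM^s$ is $\bigoplus_{i\le j}M^s_i/EM^s_i$.
\end{Lemma}

\begin{proof}
We use the long exact sequences of \eqref{Eq:Nygaard}. First we claim that $\psi_j:h^s(\cN^j)\to M^s$ is injective for $s\le N$. This holds for $j\ge d$. Assume it for $j+1$, and let $\psi_j(y)=0$. By \eqref{Eq:injective}, $y$ maps to zero in $h^s(\Fil_j)$, so $y=t(y')$. Then $E\psi_{j+1}(y')=0$, so $y'=0$. This proves the claim. Since $\psi_jt=E\psi_{j+1}$, it follows that $t$ is injective in degrees $\le N$. Hence $h^s(\cN^j)\to h^s(\Fil_j)$ is surjective for $s<N$.

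Let $s<N$, and let $I_j\subseteq M^s$ be the image of $\psi_j$. By \eqref{Eq:injective}, an element $y\in h^s(\cN^j)$ lies in the image of $t$ if and only if $\psi_j(y)\in EM^s$. Therefore
\[
EI_{j+1}=I_j\cap EM^s .
\]
Proposition \ref{Pr:prismatic} gives $I_0=\bigoplus_iE^iM_i^s$. By induction, $I_j=\bigoplus_iE^{\max(i-j,0)}M_i^s$. The image of $h^s(\Fil_j)$ is the image of $I_j$ in $M^s/EM^s$, which proves the lemma.
\end{proof}

For $s<N$, \eqref{Eq:injective} in degrees $s$ and $s+1$ and Lemma \ref{Le:conjugate} give
\[
h^s(\gr_j)=h^s(\Fil_j)/h^s(\Fil_{j-1})\cong M_j^s/EM_j^s .
\]
We trivialize the twists by powers of $E$ and of a fixed generator of $\FS\{-1\}$. The result is
\[
H^{s-j}(\cX/p^m,\Omega^j)\cong V_j^s\otimes W .
\]
In case (a), by \eqref{Eq:etale-realization} and Lemma \ref{Le:Leray-Hirsch}, the filtration of the ring $\bigoplus_sM^s$ by the sums over $i\le j$ is multiplicative, and its graded ring has the product of $H^*(\Pi,\ZZ/p^m)\otimes H^*(\Fl)$. So the isomorphisms respect products.

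All isomorphisms are compatible with change of $m$, and all modules in them have finite length. We can therefore pass to the limit over $m$. This proves Theorem \ref{Th:B}. \qed

\section{Complements}
\label{Se:complements}

\subsection{Chern classes}

Let $G=\GL_h$ and $0<r<h$. A vector bundle on $\cX_n$ has Chern classes in $H^i(\cX_n,\Omega^i)$, which satisfy the Whitney formula; see \cite{Tot}.

\begin{Lemma}
\label{Le:c1}
If $p>2$, then $c_1(\omega_X)\ne0$ in $H^1(\cX/p,\Omega^1)$.
\end{Lemma}

\begin{proof}
Otherwise the class vanishes on some $\cX_{n,k}$. Then $\det\omega_X$ has a connection $\nabla$, functorially on smooth $k$-schemes over $\cX_{n,k}$. Let $\mathrm{Ha}$ be the Hasse invariant, a section of $(\det\omega_X)^{p-1}$. On the ordinary locus, $\nabla(\mathrm{Ha})/\mathrm{Ha}$ is a $1$-form. Its two pullbacks to $U_n^1$ agree, so by \eqref{Eq:four-term} it is a section of $\Omega_0=\omega_X\otimes\omega_{X^\vee}$.

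An ordinary point over $k$ has the automorphism which is $-1$ on the multiplicative part and $1$ on the \'etale part. It acts by $-1$ on the fiber of $\Omega_0$. So the section vanishes, and $\mathrm{Ha}$ is horizontal in every generically ordinary family. This is false for the family $\mathcal E[p^\infty]\times\mu_{p^\infty}^{r-1}\times(\QQ_p/\ZZ_p)^{h-r-1}$ over a modular curve, where $\mathcal E$ is the universal elliptic curve, because there $\mathrm{Ha}$ has simple zeros by Igusa's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Co:C}]
By Theorem \ref{Th:B}(a) and Nakayama's lemma it suffices to show that the Chern classes generate the ring
\[
R=\bigoplus_iH^i(\cX/p,\Omega^i)\cong H^*(\Fl)\otimes k .
\]
On $\cX_{1,k}$, the Dieudonn\'e module $\DD$ of $X[p]$ is an extension of $\Lie X^\vee$ by $\omega_X$. The graded pieces of its conjugate filtration are Frobenius pullbacks, so $c(\DD)=1$ in $R$. The relation $c(\omega_X)c(\Lie X^\vee)=1$ and the usual presentation of the cohomology of the Grassmannian define a graded ring homomorphism $\tau:H^*(\Fl)\otimes k\to R$.

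Let $\eta$ be the hyperplane class. The degree of $\Fl$ divides $d!$, so $\eta^d$ spans the socle of $H^*(\Fl)\otimes k$. By Lemma \ref{Le:c1}, $\tau(\eta)$ corresponds to a non-zero multiple of $\eta$. Thus $\tau$ does not kill the socle. So $\tau$ is injective, and it is bijective by a dimension count.
\end{proof}

\subsection{Displays}

\begin{proof}[Proof of Corollary \ref{Co:D}]
By \cite[Theorem A]{Lau}, the natural map $\cX_{n,k}\to\Disp_n^{G,\mu}$ is a gerbe banded by a finite locally free infinitesimal group scheme. A local section of such a gerbe is a finite universal homeomorphism. Hence the two stacks have the same \'etale cohomology, compatibly with change of $n$.

For a smooth $k$-scheme, the \'etale cohomology with coefficients in $\ZZ/p^m$ is the fiber of $\varphi-1$ on the crystalline cohomology over $W/p^m$ \cite[II.5]{Ill79}. By descent and passage to the limit, $R\Gamma_{\et}(\Disp^{G,\mu},\ZZ_p)$ is the fiber of $\varphi-1$ on $R\Gamma_{\cris}(\cX)$. The map $p^i\sigma-1$ on $W$ is bijective for $i>0$, and surjective with kernel $\ZZ_p$ for $i=0$. Now apply Theorems \ref{Th:A} and \ref{Th:B}.
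\end{proof}

\subsection{Small primes}

\begin{Example}
\label{Ex:small}
Let $G=\GL_h$ and $0<r<h$, and assume that $p-1$ divides both $r$ and $h-r$. We have
\[
\textstyle\bigwedge^d\Omega_0=(\det\omega_X)^{h-r}\otimes(\det\omega_{X^\vee})^{r}.
\]
A monomial in the Hasse invariants of $X$ and $X^\vee$ is a section of this line bundle which does not vanish at the ordinary points. So $H^0(\cX/p,\Omega^d)\ne0$ by Lemma \ref{Le:vanishing}, whereas $V_d^d(\ZZ/p)=0$. In particular, for $p=2$ the formula of Theorem \ref{Th:B} fails whenever $0<r<h$. The case $h=2$ shows that condition (a) cannot be replaced by $d\le p-1$.
\end{Example}

\end{document}
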